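\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newtheorem*{mainone}{Theorem~\ref{thm:main1}}
\newtheorem*{maintwo}{Theorem~\ref{thm:main2}}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\pw{\operatorname{pw}}
\newcommand\F{\mathbb F}

\begin{document}
\title{Definable decompositions for bounded rank-width and branch-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The obstruction theorems for rank-depth, linear rank-width, and rank-width determine which classes of graphs can be produced from shallow trees, from paths, and from arbitrary trees by counting monadic second-order logic (CMSO). We prove that the logic can also recover a tree from the graph. Namely, for every $k$, one CMSO formula defines a decomposition of width $O(k^2)$ in every graph of rank-width at most $k$. It follows that a class of graphs of bounded clique-width is recognizable if and only if it is CMSO-definable. This is the clique-width version of Courcelle's conjecture, which Boja\'nczyk, Grohe, and Pilipczuk proved for bounded linear clique-width. Our decomposition theorem holds for every connectivity function, and in particular for all matroids of bounded branch-width.
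\end{abstract}

\section{Introduction}
Kwon, McCarty, Oum, and Wollan~\cite{KMOW} proved that long paths are the only unavoidable vertex-minors in graphs of large rank-depth. They deduced that a class of graphs has bounded rank-depth exactly when no CMSO transduction produces all paths from it. Linear rank-width and rank-width have similar descriptions. For linear rank-width the obstructions are trees, by Boja\'nczyk and Ohlmann~\cite{BO} and Choi and Oum~\cite{ChoiOum}. For rank-width they are grids under transductions and circle graphs under vertex-minors, by Courcelle and Oum~\cite{CO} and Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}.

These theorems tell us when the graphs of a class can be \emph{produced from} trees by a transduction. To transfer the theory of tree automata to such a class, one also needs a transduction that \emph{finds} the tree in the graph. The main application concerns recognizable classes, the analogue of regular languages for graphs. Courcelle~\cite{Courcelle90} proved that CMSO-definable classes are recognizable, and conjectured the converse for bounded tree-width. Boja\'nczyk and Pilipczuk~\cite{BP16} settled this conjecture by defining tree-decompositions in the logic. For dense graphs, the following is known.

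\begin{theorem}[Boja\'nczyk, Grohe, and Pilipczuk~\cite{BGP}]\label{thm:bgp}
A class of graphs of bounded linear clique-width is recognizable if and only if it is CMSO-definable.
\end{theorem}

They left open whether the word ``linear'' can be removed. Campbell, Guillon, Kant\'e, Kim, and K\"ohler~\cite{CGKKK} showed how to define split decompositions, which covers rank-width one. Campbell, Guillon, Kant\'e, Kim, and Oum~\cite{CGKKO} proved the analogue of Theorem~\ref{thm:bgp} for matroids of bounded path-width that are representable over a fixed finite field. We solve the problem for every rank-width.

No formula can define a subcubic tree on the vertices of a large edgeless graph, so nodes of large degree must be allowed. The appropriate notion is the one that DeVos, Kwon, and Oum~\cite{DKO} used to define rank-depth, with no restriction on the radius. The width of a node is then the largest connectivity of a union of its branches. Precise definitions are in Section~\ref{sec:prelim}.

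\begin{theorem}\label{thm:main1}
For every positive integer $k$, there is a CMSO formula $\varphi(X,\bar Z)$ with the following property. If $\lambda$ is a connectivity function of branch-width at most $k$, then for some choice of the set parameters $\bar Z$, the sets $X$ satisfying $\varphi$ are precisely the sets displayed by a decomposition of $\lambda$ of width at most $48k^2$.
\end{theorem}

Here the formula has access to $\lambda$ only through tests of the form $\lambda(X)\le i$. Taking $\lambda$ to be the cut-rank function of a graph, we obtain our second result. Recall that bounded rank-width and bounded clique-width are equivalent~\cite{OS}.

\begin{theorem}\label{thm:main2}
Let $k$ be a positive integer and let $\mathcal X$ be a recognizable class of graphs. Then some CMSO sentence agrees with $\mathcal X$ on all graphs of rank-width at most $k$. Moreover, a class of graphs of bounded clique-width is recognizable if and only if it is CMSO-definable.
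\end{theorem}

As in~\cite{BP16}, we first reduce to pieces of bounded path-width and then decompose those pieces. Both steps are different from the earlier ones, which use paths in a graph and Simon's factorization forests. We use submodularity instead, and we do not rely on~\cite{BP16} or~\cite{BGP}. The first step removes separations in increasing order. Its main idea is to regard a set as small when it has small \emph{path-width}, rather than few elements. Arbitrarily many small sets can be moved across a separation, one after another, at a bounded total cost in path-width. This lets us remove the overlaps that would otherwise prevent a definable choice.

Section~\ref{sec:prelim} contains the definitions and the basic lemmas on logic and path-width. We prove Theorem~\ref{thm:main1} in Section~\ref{sec:proof}. In Section~\ref{sec:rec} we deduce Theorem~\ref{thm:main2} and a consequence for matroids. Section~\ref{sec:remarks} returns to the obstruction theorems and ends with a question.

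\section{Preliminaries and basic lemmas}\label{sec:prelim}
All sets and graphs are finite, and graphs are simple. We write $X+a$ for $X\cup\{a\}$ and $X-a$ for $X\setminus\{a\}$. Two sets \emph{overlap} if they intersect and neither contains the other.

\subsection{Connectivity functions and decompositions}
A \emph{connectivity function} on a set $E$ is an integer-valued function $\lambda$ on the subsets of $E$ such that $\lambda(\emptyset)=0$, $\lambda(X)=\lambda(E\setminus X)$, and
\begin{equation}\label{eq:sub}
\lambda(X)+\lambda(Y)\ge\lambda(X\cap Y)+\lambda(X\cup Y).
\end{equation}
We call $\lambda(X)$ the \emph{order} of $X$. Orders are non-negative, and
\begin{equation}\label{eq:posi}
\lambda(X)+\lambda(Y)\ge\lambda(X\setminus Y)+\lambda(Y\setminus X).
\end{equation}
In particular, each of $X\cap Y$, $X\cup Y$, and $X\setminus Y$ has order at most $\lambda(X)+\lambda(Y)$. Ground sets with at most two elements are trivial for our purposes, so we assume that $\abs E\ge3$. For a partition $\mathcal P$ of $E$, let $\lambda^{\mathcal P}$ be the connectivity function on $\mathcal P$ that gives to a set of parts the order of its union. We often identify a set of parts with its union.

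A \emph{decomposition} of $\lambda$ is a tree without nodes of degree two whose set of leaves is $E$. Deleting an edge splits $E$ into two sets, which are said to be \emph{displayed}. Deleting a non-leaf node $v$ gives a partition $\mathcal P_v$ of $E$, and $\lambda^{\mathcal P_v}$ is the \emph{torso} at $v$. The \emph{width} of the decomposition is the largest value taken by any torso. The \emph{branch-width} of $\lambda$ is the least width of a decomposition whose non-leaf nodes have degree three. The \emph{cut-rank} of a vertex set $X$ in a graph $G$ is the binary rank of the $X\times(V(G)\setminus X)$ submatrix of the adjacency matrix. It is a connectivity function, and its branch-width is the \emph{rank-width} of $G$.

A \emph{hierarchy} on a non-empty set $A$ is a family of non-empty subsets of $A$ that contains $A$ and all singletons, and in which no two members overlap. The \emph{children} of a member are the maximal members properly contained in it. If $A\subseteq E$, then the \emph{width} of the hierarchy is the largest order of a member or of a union of children of one member. A hierarchy on $E$ determines a decomposition of no larger width. Its displayed sets are the members other than $E$ and their complements. Conversely, fix $r\in E$ and a decomposition. The displayed sets avoiding $r$, together with $\{r\}$ and $E$, form a hierarchy on $E$ of the same width.

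We use two known theorems. A set $A$ is \emph{titanic} if, whenever $A$ is the union of three disjoint and possibly empty sets, one of them has order at least $\lambda(A)$. Singletons are titanic.

\begin{theorem}[Hlin\v{e}n\'y and Oum~\cite{HO}]\label{thm:titanic}
Let $\lambda$ have branch-width at most $k$, and let $\mathcal P$ be a partition of $E$ into titanic sets of order at most $k$. Then $\lambda^{\mathcal P}$ has branch-width at most $k$.
\end{theorem}

A family of non-empty subsets of a set is \emph{weakly partitive} if it contains the whole set and all singletons, and contains $X\cap Y$, $X\cup Y$, and $X\setminus Y$ whenever it contains overlapping sets $X$ and $Y$. A member is \emph{strong} if it overlaps no member. The strong members form a hierarchy.

\begin{theorem}[Chein, Habib, and Maurer~\cite{CHM}]\label{thm:partitive}
Let $S$ be a strong member of a weakly partitive family, and suppose that it has $m\ge2$ children in the hierarchy of strong members. Then one of the following holds.
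\begin{enumerate}[(a)]
\item No union of at least $2$ and at most $m-1$ children of $S$ is a member.
\item We have $m\ge3$, and the children of $S$ can be ordered so that every union of consecutive children is a member.
\end{enumerate}
\end{theorem}

\subsection{Logic}
Monadic second-order (MSO) formulas quantify over elements and sets of elements. CMSO formulas may also test whether $\abs X\equiv a\pmod m$ for constants $a$ and $m$. For connectivity functions, the other atomic formulas are $x=y$, $x\in X$, and $\lambda(X)\le i$ for constants $i$. For graphs, the last of these is replaced by adjacency, so there is no quantification over sets of edges. A formula $\varphi(X,\bar Z)$ and a choice of sets $\bar Z$, called \emph{parameters}, \emph{define} the family of sets $X$ that satisfy it. A \emph{transduction} chooses parameters, takes a fixed number of copies of its input, and defines a new structure on them by formulas; see~\cite{CE}.

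The next lemma is known~\cite{Boj23,CGKKK}. We give a short proof, following the idea of weights modulo three from~\cite{Boj23}. It is the only source of counting in Theorem~\ref{thm:main1}.

\begin{lemma}\label{lem:name}
There is a CMSO formula that, given a predicate for a hierarchy on $A$ and four suitable parameters, defines an injection from the non-singleton members to $A$.
\end{lemma}
\begin{proof}
Suppose that a child $c(X)$ is chosen for each non-singleton member $X$. We give the members weights in $\{0,1,2\}$ from the top down, starting with weight $0$ for $A$. If $X$ has non-zero weight, then $c(X)$ receives the same weight and the other children receive $0$. If $X$ has weight $0$, then $c(X)$ receives $2$, one other child receives $1$, and the rest receive $0$. The weight of a member is the sum modulo three of the weights of its elements, and $c(X)$ is the unique child of largest weight. Thus two parameters suffice to define $c$.

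Use four parameters to define distinct children $c_1(X)$ and $c_2(X)$ of each $X$. Map $X$ to the element $e$ reached from $c_1(X)$ by applying $c_2$ repeatedly. Then $X$ is the smallest non-singleton member $Y$ with $e\in Y\setminus c_2(Y)$. So the map is injective and definable.
\end{proof}

Consequently, once a hierarchy is defined, further parameters can store a label from a fixed finite set on every member. We can also quantify over such labellings.

A class $\mathcal A$ of connectivity functions \emph{reduces} to a class $\mathcal B$ if one CMSO formula defines, in every member of $\mathcal A$ and for suitable parameters, the displayed sets of a decomposition whose torsos all belong to $\mathcal B$. We do not distinguish between isomorphic functions.

\begin{lemma}\label{lem:compose}
If $\mathcal A$ reduces to $\mathcal B$ and $\mathcal B$ reduces to $\mathcal C$, then $\mathcal A$ reduces to $\mathcal C$.
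\end{lemma}
\begin{proof}
Let $\varphi$ and $\psi$ be the two formulas. Define a decomposition by $\varphi$, and turn it into a hierarchy by choosing an element $r$. Each torso corresponds to a non-singleton member $X\ne E$, and its parts are the children of $X$ and $E\setminus X$. Choose parameters for $\psi$ in every torso. Label each member $Y$ with two lists. The first says which parameters of its parent's torso contain $Y$, and the second says which parameters of its own torso contain $E\setminus Y$. These labels can be stored by Lemma~\ref{lem:name}.

Given $X$, we can now evaluate $\psi$ in the torso of $X$. Sets of parts are represented by their unions, and they are counted by choosing one element from each part. Hence a single formula defines all sets that $\psi$ defines in some torso. These are the displayed sets of the tree obtained by replacing each non-leaf node with the decomposition of its torso. All torsos of this tree belong to $\mathcal C$.
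\end{proof}

\subsection{Path-width}
For disjoint sets $L,A\subseteq E$, let $\pw(L,A)$ be the least $p$ such that $A$ has an ordering with $\lambda(L\cup P)\le p$ for every initial segment $P$, including $\emptyset$ and $A$. We write $\pw(A)$ for $\pw(\emptyset,A)$, and we call $\pw(E)$ the \emph{path-width} of $\lambda$. A set is \emph{$p$-small} if it is contained in a set $Y$ with $\pw(Y)\le p$. Thus subsets of $p$-small sets are $p$-small.

\begin{lemma}\label{lem:small}
\begin{enumerate}[(i)]
\item If $X$ is $p$-small, then $\pw(X)\le p+\lambda(X)$.
\item Let $X_0\subseteq X_1\subseteq\dots\subseteq X_m$ be sets of order at most $c$ such that every $X_i\setminus X_{i-1}$ is $p$-small. Then $\pw(X_0,X_m\setminus X_0)\le p+2c$. In particular, if $X_0=\emptyset$, then $X_m$ is $(p+2c)$-small.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), restrict to $X$ an ordering that witnesses smallness. Its initial segments have the form $P\cap X$ with $\lambda(P)\le p$. For (ii), do this for each difference and concatenate the orderings. The resulting sets have the form $X_{i-1}\cup(P\cap X_i)$ with $\lambda(P)\le p$.
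\end{proof}

Let $\kappa(L,A)=\min_{P\subseteq A}\lambda(L\cup P)$, and call $P\subseteq A$ \emph{tight} if it attains this minimum. By \eqref{eq:sub}, unions and intersections of tight sets are tight. Let $P_0$ and $P_1$ be the smallest and the largest tight set. The \emph{atoms} of $(L,A)$ are the classes of elements of $A$ that belong to the same tight sets. Each of $P_0$ and $A\setminus P_1$ is an atom unless it is empty. The remaining atoms are \emph{inner}.

For inner atoms, write $D'\le D$ if every tight set containing $D$ contains $D'$. This is a partial order, and the tight sets are exactly the unions of $P_0$ with a down-set of inner atoms. For an inner atom $D$, let $I_D$ be the union of $P_0$ and the atoms strictly below $D$. Put $I_D=\emptyset$ for $D=P_0$, and put $I_D=P_1$ for $D=A\setminus P_1$. In every case, let $L_D=L\cup I_D$.

The following recursion is in the spirit of Nagamochi's work on linear layouts of submodular functions~\cite{Nagamochi}.

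\begin{lemma}\label{lem:atoms}
Let $A$ be non-empty. Then $\pw(L,A)$ is the maximum of $\pw(L_D,D)$ over all atoms $D$. If $a$ and $b$ are distinct elements of an atom $D$, then $\kappa(L_D+a,D-a-b)>\kappa(L,A)$.
\end{lemma}
\begin{proof}
By \eqref{eq:sub}, replacing $P\subseteq A$ by its union or its intersection with a tight set does not increase $\lambda(L\cup P)$. The set $I_D$ is tight or empty, and $I_D\cup D$ is tight or equal to $A$. Therefore $\lambda(L_D\cup(P\cap D))\le\lambda(L\cup P)$ for all $P\subseteq A$. This gives $\pw(L_D,D)\le\pw(L,A)$.

For the reverse inequality, list $P_0$ first, then the inner atoms along a linear extension, and then $A\setminus P_1$. Order each atom optimally. If $J$ is the union of the atoms before an inner atom $D$, then $J$ and $I_D$ are tight and $I_D\subseteq J$. Hence, for $P\subseteq D$,
\[
\lambda(L\cup J\cup P)\le\lambda(L\cup J)+\lambda(L_D\cup P)-\lambda(L_D)=\lambda(L_D\cup P).
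\]
For the other two atoms we have $J=I_D$. This proves the first assertion. The second holds because no tight set contains $a$ and avoids $b$.
\end{proof}

\begin{lemma}\label{lem:pwdef}
For every $p$, the statements ``$\pw(L,A)\le p$'' and ``$X$ is $p$-small'' are expressible in MSO.
\end{lemma}
\begin{proof}
For $j=p+1,p,\dots,0$, we construct a formula $\psi_j(L,A)$ that expresses $\pw(L,A)\le p$ for pairs with $\kappa(L,A)\ge j$. Let $\psi_{p+1}$ be false. The formula $\psi_j$ first requires $\lambda(L)\le p$. Then $\kappa(L,A)\le p$, so tight sets, atoms, and the sets $L_D$ are definable. It further requires that every atom $D$ satisfy the following.
\begin{itemize}
\item Both $L_D$ and $L_D\cup D$ have order at most $p$.
\item Either $\abs D=1$, or $\psi_{j+1}(L_D+a,D-a-b)$ holds for some distinct $a,b\in D$.
\end{itemize}
This is correct by Lemma~\ref{lem:atoms}, since $a$ and $b$ are the first and last elements of an ordering of $D$. The formula $\psi_0$ expresses the first statement, and the second follows.
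\end{proof}

\section{The proof}\label{sec:proof}
We begin with functions of bounded path-width. By Lemma~\ref{lem:atoms}, the main task is to arrange the inner atoms. We cannot define a linear extension of their order, but we can define a hierarchy. A set of inner atoms is \emph{convex} if it is a difference of two down-sets. Every antichain is convex. The union of a convex set is a difference of two sets of order $\kappa(L,A)$, so its order is at most $2\kappa(L,A)$.

\begin{lemma}\label{lem:depth}
Let $Q_0\supseteq Q_1\supseteq\dots\supseteq Q_d$ be sets of inner atoms of $(L,A)$. Suppose that for each $t<d$, there are distinct comparable atoms $C_t,D_t\in Q_t$ such that $C_t$ is incomparable with every atom in $Q_{t+1}$. Then $d\le2\kappa(L,A)$.
\end{lemma}
\begin{proof}
Let $\kappa=\kappa(L,A)$ and $S_t=C_0\cup\dots\cup C_{t-1}$. The atoms $C_0,\dots,C_{d-1}$ form an antichain, so $\lambda(S_d)\le2\kappa$. It suffices to show that $\lambda(S_{t+1})>\lambda(S_t)$ for $t<d$. Note that $C_t$ and $D_t$ are incomparable with each of $C_0,\dots,C_{t-1}$.

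If $D_t<C_t$, then let $J$ be the smallest tight set containing $S_t$. It avoids $C_t$ and $D_t$, so $J\cup C_t$ is not tight. Applying \eqref{eq:sub} to $S_{t+1}$ and $L\cup J$ gives
\[
\lambda(S_{t+1})+\kappa\ge\lambda(S_t)+\lambda(L\cup J\cup C_t)>\lambda(S_t)+\kappa.
\]
If $D_t>C_t$, then let $J$ be the largest tight set disjoint from $S_t$. It contains $C_t$ and $D_t$, so $J\setminus C_t$ is not tight. Now \eqref{eq:posi}, applied to the same two sets, gives the conclusion.
\end{proof}

\begin{proposition}\label{prop:linear}
For every $p$, there is an MSO formula $\varphi(X,L,A,\bar Z)$ with the following property. If $A\ne\emptyset$ and $\pw(L,A)\le p$, then for some subsets $\bar Z$ of $A$, the formula defines a hierarchy on $A$ of width at most $2p$.
\end{proposition}
\begin{proof}
We use downward induction on $j$ to obtain a formula for the pairs with $\kappa(L,A)\ge j$. There are no such pairs for $j=p+1$. For the induction step we build the hierarchy in three stages, omitting empty sets throughout.

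First, take the sets $A$, $P_1$, $A\setminus P_1$, $P_0$, and $P_1\setminus P_0$.

Second, we decompose $P_1\setminus P_0$ into inner atoms. We process convex sets recursively, starting with the set of all inner atoms. Let $Q$ be the current convex set. If $Q$ is an antichain, then its atoms become its children. Otherwise, choose a maximal chain $C_1<\dots<C_m$ in $Q$ with $m\ge2$. Let $Q(i)$ be the set of atoms of $Q$ that are at most $C_i$. Let $Q'(i)=Q(i+1)-C_{i+1}$ for $i<m$, and let $Q'(m)=Q$. Then
\[
\{C_1\}=Q(1)\subseteq Q'(1)\subset Q(2)\subseteq Q'(2)\subset\dots\subset Q(m)\subseteq Q'(m)=Q.
\]
Add these sets and their consecutive differences to the hierarchy. All of them are convex. Then process each non-empty set $Q'(i)\setminus Q(i)$.

By the maximality of the chain, $C_i$ is incomparable with every atom of $Q'(i)\setminus Q(i)$. It is comparable with another atom of $Q$, because $m\ge2$. So Lemma~\ref{lem:depth} shows that the recursion has at most $2p+1$ levels. The sets processed at one level are disjoint, and we use one parameter for the union of the chains chosen at that level. All sets of this stage are then definable.

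Third, consider an atom $D$ with $\abs D\ge2$. By Lemma~\ref{lem:atoms}, it has an ordering that witnesses $\pw(L_D,D)\le p$. Let $a$ and $b$ be its first and last elements, and add $D-b$, $\{b\}$, $\{a\}$, and $D-a-b$. We have $\pw(L_D+a,D-a-b)\le p$ and $\kappa(L_D+a,D-a-b)\ge j+1$. So, if $D-a-b$ is non-empty, the induction hypothesis gives a definable hierarchy on it, which we add as well. Two parameters record the elements $a$ and $b$ for all atoms. The parameters supplied by induction lie inside the respective atoms. We can therefore take their unions, and recover them by intersecting with $D$.

The resulting family is a definable hierarchy on $A$. Outside the hierarchies supplied by induction, every member is a difference of two sets of order at most $p$. Such a member has at most two children unless it comes from an antichain, and in that case every union of its children is convex. Hence the width is at most $2p$.
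\end{proof}

We say that $\lambda$ is \emph{$(j,p)$-connected} if, for every set $X$ of order less than $j$, one of $X$ and $E\setminus X$ is $p$-small. This is modelled on the connectivity notion of Geelen, Gerards, Robertson, and Whittle~\cite{GGRW}, with path-width in place of cardinality. Let $\mathcal C(k,j,p)$ be the class of $(j,p)$-connected functions of branch-width at most $k$. The next proposition is the heart of the proof.

\begin{proposition}\label{prop:main}
Let $k\ge1$, $0\le j\le k$, and $p\ge0$. Then $\mathcal C(k,j,p)$ reduces to $\mathcal C(k,j+1,p+11k)$.
\end{proposition}
\begin{proof}
Let $\lambda\in\mathcal C(k,j,p)$, and set
\[
p_0:=p+4k,\qquad p_1:=p+6k,\qquad q:=p+11k.
\]
If $\lambda$ is $(j+1,p_1)$-connected, then we take the decomposition with a single non-leaf node. Otherwise, there is a partition $(R,U)$ of $E$ such that $\lambda(R)=j$ and neither side is $p_1$-small. The set $R$ is our only parameter, and we use $R=\emptyset$ to indicate the first case.

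We construct a hierarchy on $U$. The same construction with $R$ and $U$ exchanged gives a hierarchy on $R$, and together they determine the decomposition. By symmetry, it suffices to examine the torsos that come from $U$.

Since $R$ is not $p$-small, every subset of $U$ that is not $p$-small has order at least $j$. Let $\mathcal F$ be the family of subsets of $U$ that have order $j$ and are not $p$-small. For $X,Y\in\mathcal F$, inequalities \eqref{eq:sub} and \eqref{eq:posi} give the following.
\begin{enumerate}[(F1)]
\item If $X\cap Y$ is not $p$-small, then $X\cap Y,\ X\cup Y\in\mathcal F$.
\item If neither $X\setminus Y$ nor $Y\setminus X$ is $p$-small, then both belong to $\mathcal F$.
\end{enumerate}

\medskip\noindent\emph{Terminals.}
Call $X\in\mathcal F$ \emph{reduced} if it is not $p_0$-small and there is no proper subset $X'\in\mathcal F$ of $X$ such that $X\setminus X'$ is $p$-small. A \emph{seed} is an inclusion-minimal reduced set.

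\begin{claim}\label{cl:seed}
A subset $X$ of $U$ of order at most $j$ that contains no seed is $p_1$-small.
\end{claim}
We may assume that $X\in\mathcal F$. No subset of $X$ is reduced. So we can repeatedly remove non-empty $p$-small sets, staying in $\mathcal F$, until a $p_0$-small set remains. By Lemma~\ref{lem:small}(ii), $X$ is $(p_0+2k)$-small. This proves the claim.

\begin{claim}\label{cl:overlap}
If distinct seeds $X$ and $Y$ intersect, then $X\cap Y\in\mathcal F$ and $X$ is $(p_1+2k)$-small.
\end{claim}
Suppose that $X\cap Y$ is $p$-small. Its order is at most $2k$. If $X\setminus Y$ were also $p$-small, then $X$ would be $p_0$-small by Lemma~\ref{lem:small}(ii). So $X\setminus Y$ is not $p$-small, and likewise $Y\setminus X$ is not. By (F2) we have $X\setminus Y\in\mathcal F$, contradicting that $X$ is reduced.

Thus $X\cap Y\in\mathcal F$ by (F1). It is a proper subset of both seeds. As they are reduced, neither $X\setminus Y$ nor $Y\setminus X$ is $p$-small, and so $X\setminus Y\in\mathcal F$. The sets $X\cap Y$ and $X\setminus Y$ are proper subsets of a seed, so they are $p_1$-small by Claim~\ref{cl:seed}. Lemma~\ref{lem:small}(ii) completes the proof of the claim.

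\smallskip
Form the intersection graph of the seeds. A \emph{terminal} is the union of the seeds in one component of this graph. Terminals are pairwise disjoint, and there is at least one by Claim~\ref{cl:seed}. Order the seeds of a component so that each one after the first meets an earlier one. By Claim~\ref{cl:overlap} and (F1), all partial unions belong to $\mathcal F$. Hence every terminal belongs to $\mathcal F$. Moreover, a terminal made of more than one seed is $(p_1+4k)$-small by Lemma~\ref{lem:small}(ii). Using Claim~\ref{cl:seed} for a terminal that is a single seed, we obtain the following.

\begin{claim}\label{cl:terminal}
A proper subset of a terminal that has order at most $j$ is $(p_1+4k)$-small.
\end{claim}

\noindent\emph{Cuts and points.}
A \emph{cut} is a member of $\mathcal F$ that contains at least one terminal and contains every terminal that it meets. For instance, $U$ and the terminals are cuts. Among the elements of $U$ outside the terminals, call two equivalent if they belong to the same cuts, and call the equivalence classes \emph{cells}. A \emph{point} is a terminal or a cell that is not $p_1$-small. Every point is contained in or disjoint from every cut. For a cut $X$, let $\pi(X)$ be the set of points contained in $X$.

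\begin{claim}\label{cl:cuts}
Let $X$ and $Y$ be cuts. If they have a point in common, then $X\cap Y$ and $X\cup Y$ are cuts. If each contains a point outside the other, then $X\setminus Y$ and $Y\setminus X$ are cuts.
\end{claim}
Points are not $p$-small, so the sets in question belong to $\mathcal F$ by (F1) and (F2). Each of them contains a point and splits no terminal. If that point is a cell, then the set is not $p_1$-small. It then contains a seed by Claim~\ref{cl:seed}, and hence a terminal. This proves the claim.

\begin{claim}\label{cl:arm}
If $X\subseteq Y$ are cuts with $\pi(X)=\pi(Y)$, then $\pw(X,Y\setminus X)\le p_1+2k$.
\end{claim}
Take a maximal chain of cuts from $X$ to $Y$, and let $Z\subset Z'$ be consecutive in it. The set $D=Z'\setminus Z$ contains no point, and so it is a union of cells. Suppose that a cut $W$ contains some but not all of $D$. If $W$ and $Z$ have a point in common, then $(W\cup Z)\cap Z'$ is a cut strictly between $Z$ and $Z'$. Otherwise, $W$ and $Z'$ have no point in common, and $(Z'\setminus W)\cup Z$ is such a cut. Both statements follow from Claim~\ref{cl:cuts}, and both contradict maximality. Thus $D$ is a single cell. It is not a point, so it is $p_1$-small. The claim now follows from Lemma~\ref{lem:small}(ii).

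\medskip\noindent\emph{The hierarchy.}
By Claim~\ref{cl:cuts}, the sets $\pi(X)$, together with all singletons, form a weakly partitive family on the set of points. Call a set $S$ of points \emph{realized} if $S=\pi(X)$ for some cut $X$. In that case there is a smallest such cut, which we denote by $X_S$. We now use the familiar uncrossing of minimal cuts, as in Gomory and Hu~\cite{GH}. For every cut $Y$, Claim~\ref{cl:cuts} and minimality give
\begin{equation}\label{eq:min}
S\subseteq\pi(Y)\ \Rightarrow\ X_S\subseteq Y,
\qquad
S\cap\pi(Y)=\emptyset\ \Rightarrow\ X_S\cap Y=\emptyset.
\end{equation}
Let $\mathcal H$ consist of $U$, its singletons, and the sets $X_S$ for all realized strong members $S$. By \eqref{eq:min}, $\mathcal H$ is a hierarchy on $U$. It contains every terminal, and its non-singleton members are cuts.

The hierarchy is MSO-definable from $R$. Indeed, smallness is definable by Lemma~\ref{lem:pwdef}, and therefore so are $\mathcal F$ and the seeds. The terminals are the minimal sets that contain a seed and contain every seed they meet. Cuts, cells, and points are then definable directly. Finally, the sets $X_S$ in $\mathcal H$ are the cuts $X$ with two properties: $\pi(X)$ overlaps $\pi(Y)$ for no cut $Y$, and no cut properly contained in $X$ has the same points.

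\medskip\noindent\emph{Branch-width of the torsos.}
Let $X$ be a non-singleton member of $\mathcal H$. The parts of its torso are the children of $X$ and $E\setminus X$. A non-singleton part $A$ has order $j$. Neither $A$ nor its complement is $p_0$-small, because one contains $R$ and the other contains a seed. Suppose that $A$ is the disjoint union of three sets of order less than $j$. Their complements are not $p$-small, so the three sets are $p$-small. Lemma~\ref{lem:small}(ii) with $c=2k$ shows that $A$ is $p_0$-small, a contradiction. So all parts are titanic and have order at most $k$. By Theorem~\ref{thm:titanic}, the torso has branch-width at most $k$.

\medskip\noindent\emph{Connectivity of the torsos.}
It remains to show that the torso of $X$ is $(j+1,q)$-connected. Let $Y\subseteq X$ be a union of children of $X$ with $\lambda(Y)\le j$. We must show that $Y$ or its complement is $q$-small \emph{in the torso}. If $Y=X$, then its complement is a single part of order $j$, so assume that $Y\ne X$.

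Suppose that $X$ is a terminal or that $Y$ contains no terminal. Then $Y$ is a union of singleton parts, and it is $(p_1+4k)$-small in $\lambda$ by Claim~\ref{cl:terminal} or Claim~\ref{cl:seed}. Lemma~\ref{lem:small}(i) gives $\pw(Y)\le p_1+5k=q$, and the same ordering can be used in the torso. So we may assume that $X$ is not a terminal and that $Y$ contains a terminal. Then $Y$ is a cut.

Call a cut an \emph{arm} if it is a union of children of $X$, exactly one of which, say $Z$, is not a singleton, and its set of points is $\pi(Z)$. List the part $Z$ first and apply Claim~\ref{cl:arm}. This shows that an arm has an ordering in the torso whose initial segments have order at most $p_1+2k$.

Let $S=\pi(X)$. If $X\ne X_S$, then $X=U$, the only non-singleton child of $X$ is $X_S$, and $Y$ is an arm. So assume that $X=X_S$. Then $\abs S\ge2$, as $X$ is not a terminal. Let $S_1,\dots,S_m$ be the children of $S$ among the strong members. The non-singleton children of $X$ are the sets $X_{S_i}$ with $S_i$ realized, and every other $S_i$ consists of a single cell. Hence $\pi(Y)$ is a union of some of the $S_i$. It is not all of $S$, by the minimality of $X_S$.

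In case (a) of Theorem~\ref{thm:partitive}, we have $\pi(Y)=S_i$ for some $i$. Then $Y$ is an arm, and we are done.

In case (b), we show that all of $X$ is $q$-small in the torso. Number the $S_i$ as in that case. For $2\le i\le m$, let $Y_i$ be the smallest cut whose set of points is $S_1\cup\dots\cup S_i$. For $2\le i<m$, let $W_i$ be the smallest cut whose set of points is $S_i\cup S_{i+1}$. By Claim~\ref{cl:cuts} and \eqref{eq:min}, we have $Y_{i+1}=Y_i\cup W_i$. Put
\[
A_1:=Y_2\setminus W_2,\qquad A_2:=Y_2\cap W_2,\qquad A_{i+1}:=W_i\setminus Y_i\quad(2\le i<m).
\]
These sets partition $Y_m=X$. By Claim~\ref{cl:cuts}, each $A_i$ is a cut with $\pi(A_i)=S_i$. It contains $X_{S_i}$ by \eqref{eq:min}, so it is an arm. Every union $A_1\cup\dots\cup A_i$ has order $j$. Concatenating the orderings of the arms gives an ordering of the children of $X$ whose initial segments have order at most $p_1+3k\le q$. This proves the proposition.
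\end{proof}

\begin{mainone}
For every positive integer $k$, one CMSO formula with set parameters defines a decomposition of width at most $48k^2$ in every connectivity function of branch-width at most $k$.
\end{mainone}
\begin{proof}
Every function of branch-width at most $k$ belongs to $\mathcal C(k,0,0)$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:compose}, this class reduces to $\mathcal C(k,k+1,p)$, where $p=11k(k+1)$.

Let $\lambda\in\mathcal C(k,k+1,p)$, and take a subcubic decomposition of width at most $k$. Each edge displays a $p$-small set. Direct the edge away from such a set, and direct it away from the leaf if it is incident with one. The latter is possible since singletons are $k$-small. Some non-leaf node has all three of its edges directed towards it. So $E$ is the disjoint union of three $p$-small sets of order at most $k$, and any two of them have a union of order at most $k$. By Lemma~\ref{lem:small}(ii), the path-width of $\lambda$ is at most $p+2k\le24k^2$.

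Proposition~\ref{prop:linear}, with $L=\emptyset$ and $A=E$, now shows that $\mathcal C(k,k+1,p)$ reduces to the class of functions whose values are all at most $48k^2$. One more application of Lemma~\ref{lem:compose} finishes the proof.
\end{proof}

A formula can check whether given parameters really define a decomposition of width at most $48k^2$. By Lemma~\ref{lem:name}, its non-leaf nodes can be represented by elements. So Theorem~\ref{thm:main1} also gives a CMSO transduction that outputs the tree together with its input. Every output is such a decomposition, and every input of branch-width at most $k$ has an output.

\section{Recognizability}\label{sec:rec}
A \emph{$c$-colored graph} is a graph with a map from its vertices to $[c]=\{1,\dots,c\}$, considered up to isomorphism. The clique-width operations are disjoint union, recoloring by a map $[c]\to[c]$, and adding all edges between two color classes. A class $\mathcal X$ of graphs is \emph{recognizable} if, for every $c$, the $c$-colored graphs admit an equivalence relation such that
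\begin{itemize}
\item it has finitely many classes,
\item it is respected by these operations, and
\item the class of a colored graph determines whether the underlying graph is in $\mathcal X$.
\end{itemize}
Every CMSO-definable class is recognizable; see~\cite{CE}.

We first turn a hierarchy into an algebraic expression, using an argument similar to the passage from rank-depth to shrub-depth in~\cite{DKO}. For use with matroids, we allow any finite field $\F$. Let $N$ be a symmetric $E\times E$ matrix over $\F$ with zero diagonal. Its cut-rank function assigns to $X$ the rank of $N[X,E\setminus X]$.

A \emph{$c$-labelling} of a hierarchy on $E$ gives each member $X$ two maps $\alpha_X,\beta_X\colon[c]\to[c]$ and a symmetric map $s_X\colon[c]^2\to\F$. It is evaluated from the bottom up. The element of a singleton has color $1$. At a non-singleton member $X$, we first recolor each child $Y$ by $\alpha_Y$. Next, whenever $u$ and $v$ lie in different children, we let the $(u,v)$-entry be the value of $s_X$ on their colors. Finally, we recolor $X$ by $\beta_X$. The \emph{value} of the labelling is the resulting matrix, with zero diagonal.

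\begin{lemma}\label{lem:label}
For every finite field $\F$ and every $\ell$, there is an integer $c$ with the following property. If a hierarchy on $E$ has width at most $\ell$ for the cut-rank function of $N$, then it has a $c$-labelling with value $N$.
\end{lemma}
\begin{proof}
For a member $X$, call two of its elements \emph{$X$-equivalent} if their rows agree outside $X$. There are at most $\abs\F^{\ell}$ classes. Number them from $1$, and let $\gamma_X(u)$ be the number of the class of $u$. We arrange that $\gamma_X$ is the coloring after the evaluation of $X$.

Let $X$ be a non-singleton member. It suffices to find a coloring $\delta$ of $X$, with a bounded number of colors, such that
\begin{itemize}
\item $\delta$ is constant on the $Y$-equivalence classes of each child $Y$,
\item $\delta(u)$ determines $\gamma_X(u)$, and
\item $\delta(u)$ and $\delta(v)$ determine $N_{uv}$ when $u$ and $v$ lie in different children.
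\end{itemize}
Choose a largest non-singular submatrix $N[I,J]$ with $I,J\subseteq X$ such that no child meets both $I$ and $J$. It may be empty, and $\abs I\le\ell$. Call a child \emph{special} if it meets $I\cup J$. Choose a representative of each $Y$-equivalence class of each special child $Y$. Let $Z$ consist of $I$, $J$, and these representatives, so that $\abs Z\le2\ell+2\ell\abs\F^\ell$.

For $u$ in a child $Y$, let $\delta(u)$ record $\gamma_X(u)$, the entries $N_{uz}$ for $z\in Z\setminus Y$, and the representative of $u$ if $Y$ is special. The first two requirements hold. For the third, let $u$ and $v$ lie in different children. If $v$ lies in a special child and has representative $z$, then $N_{uv}=N_{uz}$, and the case of $u$ is symmetric. If neither child is special, then $N[I+u,J+v]$ is singular by maximality. Therefore $N_{uv}=N[u,J]\,N[I,J]^{-1}N[I,v]$, which is determined by the two colors.
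\end{proof}

Labellings can be stored in parameters by Lemma~\ref{lem:name}. The entries of the value are then definable. Indeed, the colors of an element at the members containing it form a labelling of those members, which a formula can guess and check.

\begin{maintwo}
For every $k$ and every recognizable class $\mathcal X$, some CMSO sentence agrees with $\mathcal X$ on all graphs of rank-width at most $k$. A class of bounded clique-width is recognizable if and only if it is CMSO-definable.
\end{maintwo}
\begin{proof}
Graphs with at most two vertices can be listed explicitly. For fixed $i$, the statement that $X$ has cut-rank at most $i$ is definable, since it forbids non-singular submatrices of order $i+1$. So Theorem~\ref{thm:main1} applies to graphs. Let $c$ be given by Lemma~\ref{lem:label} for the binary field and $\ell=48k^2$.

For a symmetric map $s\colon[c]^2\to\{0,1\}$, let $G\oplus_sH$ be the disjoint union of $c$-colored graphs $G$ and $H$ with edges added between them according to $s$. This operation can be expressed by clique-width operations with $2c$ colors. Thus recognizability gives an equivalence relation on $c$-colored graphs, with finitely many classes, that is respected by every $\oplus_s$ and by recoloring and that determines membership in $\mathcal X$. Call its classes \emph{states}.

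Each $\oplus_s$ is associative and commutative, so it makes the states into a finite commutative semigroup. A product in such a semigroup depends only on the multiplicities of its factors up to a fixed threshold and modulo a fixed period. Hence CMSO can compute the state at a member of a labelled hierarchy from the labels and the states at its children.

Our sentence asserts the existence of the following.
\begin{itemize}
\item Parameters that define a hierarchy through the formula of Theorem~\ref{thm:main1}, and that define an injection as in Lemma~\ref{lem:name}.
\item A $c$-labelling whose value is the adjacency matrix of the graph.
\item An assignment of states to the members that is correct at the singletons, is consistent at every other member, and puts the whole graph in $\mathcal X$.
\end{itemize}
Every graph satisfying this sentence is in $\mathcal X$. Conversely, every graph in $\mathcal X$ of rank-width at most $k$ satisfies it, by Theorem~\ref{thm:main1} and Lemma~\ref{lem:label}.

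If $\mathcal X$ has bounded clique-width, then it has rank-width at most $k$ for some $k$, and the sentence defines exactly $\mathcal X$. The converse implication was recalled above.
\end{proof}

An MSO sentence that uses a linear order of the vertices is \emph{order-invariant} if its truth does not depend on that order. Courcelle~\cite{Courcelle96} showed that such sentences define recognizable classes. On general finite structures they are more expressive than CMSO, by Ganzow and Rubin~\cite{GR}. Theorem~\ref{thm:main2} rules this out for bounded clique-width.

\begin{corollary}
On every class of graphs of bounded clique-width, every order-invariant MSO sentence is equivalent to a CMSO sentence.
\end{corollary}

We turn to matroids, which are presented to the logic by a predicate for independent sets. The connectivity function of a matroid $M$ is $\lambda_M(X)=r(X)+r(E\setminus X)-r(E)$. No representability is needed in the first part of the next corollary.

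\begin{corollary}\label{cor:matroid}
For every $k$, a CMSO transduction produces a decomposition of width at most $48k^2$ from every matroid $M$ for which $\lambda_M$ has branch-width at most $k$. For every finite field $\F$, another CMSO transduction produces an $\F$-representation from every such matroid that is representable over $\F$.
\end{corollary}
\begin{proof}
Let $B_1$ and $B_2$ be maximal independent subsets of $X$ and $E\setminus X$. Then $\lambda_M(X)\le i$ if and only if $B_1\cup B_2$ can be made independent by removing at most $i$ elements. This is definable, so Theorem~\ref{thm:main1} gives the first assertion.

If $[I\,|\,D]$ represents $M$ with respect to a basis $B$, then $\lambda_M$ is the cut-rank function of $\left(\begin{smallmatrix}0&D\\D^{\mathsf T}&0\end{smallmatrix}\right)$. By Lemma~\ref{lem:label}, this matrix is the value of a labelling of our hierarchy. The transduction guesses $B$ and the labelling, and checks that the resulting matrix $[I\,|\,D]$ has the same dependent sets as $M$. This check is expressible in CMSO. A vector over $\F$ is a partition into $\abs\F$ sets, and each linear equation is evaluated by counting modulo the characteristic.
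\end{proof}

\section{Concluding remarks}\label{sec:remarks}
\subsection{When can a class be encoded by trees?}
Say that a class $\mathcal G$ of graphs is \emph{encoded by trees} if there are two CMSO transductions as follows. The first produces, from each $G\in\mathcal G$, at least one rooted tree labelled from a fixed finite set. The second recovers $G$, up to isomorphism, from every tree so produced. The known obstructions to bounded rank-width turn out to be the only obstructions to such an encoding.

\begin{corollary}
The following are equivalent for a class $\mathcal G$ of graphs.
\begin{enumerate}[(a)]
\item $\mathcal G$ is encoded by trees.
\item $\mathcal G$ has bounded rank-width.
\item Some circle graph is not isomorphic to a vertex-minor of any graph in $\mathcal G$.
\item No CMSO transduction produces all square grids from $\mathcal G$.
\end{enumerate}
\end{corollary}
\begin{proof}
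The equivalence of (b) and (c) is in~\cite{GKMW}, and that of (b) and (d) is in~\cite{CO}. Images of labelled trees under CMSO transductions have bounded clique-width~\cite{CE}, so (a) implies (b). Given (b), the labelled hierarchies from Theorem~\ref{thm:main1} and Lemma~\ref{lem:label} provide the encoding.
\end{proof}

\subsection{Tree-width and optimal width}
Theorem~\ref{thm:main1} also gives a new construction of definable tree-decompositions, in CMSO with quantification over sets of edges. For a set $X$ of edges of a graph, let $\lambda(X)$ count the vertices incident with both $X$ and its complement. At a node of width at most $\ell$, at most $2\ell$ vertices are incident with two different parts, since a random union of parts counts each of them with probability at least $1/2$. Take these vertices as the bag of the node, and take the ends of an edge as the bag of its leaf. Apart from isolated vertices, this is a tree-decomposition of width $O(k^2)$ for graphs of tree-width at most $k$.

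For tree-width, Boja\'nczyk and Pilipczuk~\cite{BP22} later showed that a decomposition of optimal width can be defined. Our proof loses $O(k)$ at each of the $k+1$ orders, and we do not know whether this loss is necessary.

\begin{question}
Does Theorem~\ref{thm:main1} hold with $O(k)$ in place of $48k^2$?
\end{question}

\end{document}
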